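\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{statement}{Statement}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}

\def\proof{\smallskip\noindent{\it Proof.} }
\def\limn{\lim_{n\to\infty}}
\def\e{\epsilon}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\bZ{{\mathbb Z}}
\def\cU{{\cal U}}
\def\cO{{\cal O}}
\def\cR{{\cal R}}
\def\cL{{\cal L}}
\def\rk{\operatorname{Rank}}
\def\im{\operatorname{Im}}
\def\Fo{F\o lner}

\begin{document}

\title{Uniform spectral approximation for all weakly convergent sequences of finite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We prove that along every Benjamini--Schramm
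convergent sequence of finite graphs, the spectral distribution functions of
pattern-invariant operators of a given range converge uniformly, both in the
energy and in the operator. The graphs need not be hyperfinite and the
coefficients are arbitrary complex numbers. It follows that the integrated
density of states of an amenable graph is a uniform limit whenever it exists.

\tableofcontents

\section{Introduction}
Local statistics of a large graph determine the moments of its spectral
measure. It is much less clear whether they determine the multiplicity of an
eigenvalue, or the number of eigenvalues below a given energy. This problem is
studied in mathematical physics as the uniform existence of the integrated
density of states, and in group theory as L\"uck approximation. We begin with the
problem and the two settings in which it has been solved.

\subsection{The integrated density of states of an amenable graph}
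For a Hermitian matrix $B$ let $N_B(\lambda)$ be the proportion of its
eigenvalues that are at most $\lambda$. We call $N_B$ the {\bf spectral
distribution function} of $B$.

Let $G$ be an infinite connected graph of bounded degree, with vertices and
directed edges colored by finitely many colors. A {\bf \Fo\ sequence} in $G$ is
a sequence of finite connected induced subgraphs $G_n$ with
$|\partial G_n|/|V(G_n)|\to 0$, where $\partial G_n$ consists of the vertices
of $G_n$ having a neighbor outside $G_n$. The graph is {\bf amenable} if it has
such a sequence. An operator $H$ on $\ell^2(V(G))$ is {\bf pattern-invariant of
range $s$} if $H(x,y)$ vanishes for $y$ outside the ball $B_s(x)$, and otherwise
depends only on the isomorphism class of the colored triple $(B_s(x),x,y)$.

Suppose that $H$ is self-adjoint and let $H_n$ be its compression to
$\ell^2(V(G_n))$. The {\bf integrated density of states} of $H$ {\bf exists} if
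there is a right continuous monotone function $\sigma$ such that, for every \Fo\
sequence, $N_{H_n}\to\sigma$ at the continuity points of $\sigma$. It
{\bf exists uniformly} if $\|N_{H_n}-\sigma\|_\infty\to 0$ for every \Fo\
sequence. Elek \cite{E08} asked which amenable graphs have an integrated density
of states for the Laplacian, and studied the uniform existence for general $H$.

\subsection{The hyperfinite case}
A sequence of finite graphs is {\bf weakly convergent}, in the sense of Benjamini
and Schramm \cite{BS}, if every rooted ball occurs in it with a limiting
frequency. An amenable graph has {\bf uniform patch frequency} if all its \Fo\
sequences are weakly convergent. A graph sequence is an {\bf antiexpander}, or
hyperfinite, if for every $\e>0$ its members can be cut into pieces of bounded
size by removing an $\e$ proportion of the edges. The main theorem of \cite{E08}
extends work of Lenz and Stollmann \cite{LS} on Delone sets and of Dodziuk,
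Linnell, Mathai, Schick and Yates \cite{DLM} on amenable groups.

\begin{statement}\label{s1}\cite{E08}
If an amenable graph has uniform patch frequency and all its \Fo\ sequences are
antiexpanders, then the integrated density of states of each self-adjoint
pattern-invariant operator of finite range exists uniformly.
\end{statement}
Uniform convergence is now known along all weakly convergent hyperfinite
sequences, see \cite{E12,NS,Pog}. The proofs cut the graphs into bounded pieces,
so they do not apply to expanders.

\subsection{The non-hyperfinite case}
Without hyperfiniteness, the basic tool is L\"uck's observation \cite{Lueck} that
the product of the non-zero eigenvalues of a symmetric integer matrix is a non-zero
integer. Thom \cite{Thom} treated algebraic coefficients over sofic groups, and
Ab\'ert, Thom and Vir\'ag treated graphs.

\begin{statement}\label{s2}\cite{ATV}
Along a weakly convergent sequence of graphs with bounded degrees and bounded
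integer edge weights, the spectral distribution functions of the weighted
adjacency matrices converge at every energy.
\end{statement}
For transcendental coefficients there is no such bound on the determinant.
Jaikin-Zapirain settled the case of group algebras, using the theory of
$*$-regular rings and Sylvester rank functions.

\begin{statement}\label{s3}\cite{Jai}
Let $B$ be a matrix over $\bC\Gamma$, where $\Gamma$ is a finitely generated
sofic group. Along any sofic approximation, the normalized ranks of the
matrices induced by $B$ converge to the von Neumann rank of $B$.
\end{statement}
Recently Donoso-Echenique, Pogorzelski and Schr\"odl-Baumann \cite{DPS} proved
uniform convergence for random operators over sofic groups taking finitely many
rational values. They state that the case of arbitrary real or complex
coefficients is open. Note also that Statements \ref{s2} and \ref{s3} concern
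one operator at a time.

\subsection{Our results}
We remove the hyperfiniteness, the arithmetic condition and the group. We also
prove that the convergence is uniform in the operator.

\vskip0.1in\noindent
{\bf Main result} {\it (Theorems \ref{sequence} and \ref{main}) Let
$\{G_n\}$ be any weakly convergent sequence of finite graphs and let $s\geq 0$.
The spectral distribution functions of the self-adjoint pattern-invariant
operators of range $s$ converge along $\{G_n\}$, uniformly in the energy and
uniformly over all these operators.

An amenable graph has an integrated density of states for all self-adjoint
pattern-invariant operators of finite range if and only if it has uniform patch
frequency, and then the convergence is uniform in the same sense. If the
integrated density of states of a single such operator exists, then it exists
uniformly.}

\vskip0.1in
The first part needs no bound on the degrees or on the coefficients. It answers
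the question of \cite{DPS}, and it yields Statement \ref{s3} uniformly over all
matrices of a given size and support.

The proof rests on two theorems about matrices $A_0+t_1A_1+\dots+t_kA_k$, where
the $A_j$ are sparse integer matrices. In Section \ref{gap} we bound the number of
small non-zero singular values, explicitly and for every real $t$. This already
gives uniform convergence for a fixed operator, and a short effective proof of
Statement \ref{s3}. In Section \ref{inertia} we partition the parameter space
into finitely many sets on which the inertia of all these matrices is almost
constant. This gives the uniformity in the operator, for which we obtain no rate.
Sections \ref{sequences} and \ref{infinite} contain the applications to graphs.
One question remains open, namely whether the approximation can be made
independent of the number of colors. We show at the end that a positive answer would
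imply a superlinear circuit lower bound for the Fourier transform.

Some of the devices are borrowed. Sets of values of integer polynomials serve as
almost invariant sets in real interference alignment \cite{MOMK}, and the
corresponding dimension count is familiar from amenable algebras \cite{E03}.
Passing to a tensor square to study all energies at once is close to the
discriminant argument for integer matrices (see \cite{Thom,ATV}) and to the use of
centralizers in \cite{Jai}. Our definable families are an elementary substitute
for the $*$-regular closures of \cite{Jai}.

\section{Small singular values of matrix pencils}\label{gap}
\subsection{Pencils and almost invariant sets}
\begin{definition}
Let $k\geq 0$ and $L\geq 2$ be integers. A {\bf $(k,L)$-pencil} of size $n$ is
an expression
$$A(T)=A_0+T_1A_1+\dots+T_kA_k\,,$$
where the $A_j$ are $n\times n$ integer matrices and
$\sum_j\sum_y|A_j(x,y)|\leq L$ for each row $x$. The pencil is {\bf symmetric}
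if all the $A_j$ are symmetric.
\end{definition}
Fix $t\in\bR^k$. Let $F_j\subset\bR$ be the finite set of the values $p(t)$,
where $p\in\bZ[T_1,\dots,T_k]$ has degree at most $j$ in each variable and
coefficients of absolute value at most $L^j$. These sets increase with $j$, and
for every $(k,L)$-pencil of size $n$
\begin{equation}\label{invariant}
A(t)F_j^{\,n}\subseteq F_{j+1}^{\,n}\,.
\end{equation}
For an integer $D\geq 1$ put
$$\delta(t,L,D)=\frac{\min\{|u-v|\,:\,u,v\in F_{2D},\ u\neq v\}}
{\max\{|u-v|\,:\,u,v\in F_{2D}\}}>0\,.$$

\begin{lemma}\label{folner}
Let $h_j=\ln|F_j|$. Then $h_j\geq j\ln 2$, and there is a $j$ with
$D\leq j<2D$ and $h_j/h_{j+1}\geq 1-(k+1)/D$.
\end{lemma}
\proof
The set $F_j$ contains the integers of absolute value at most $L^j$, which gives
the first claim. An integer of absolute value at most $L^{2D}$ can be written as
$c+L^Dc'$ with $|c|,|c'|\leq L^D$. Splitting the exponents in the same way, we
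write each element of $F_{2D}$ as
$$\sum_{b\in\{0,1\}^{k+1}}L^{Db_0}t_1^{Db_1}\cdots t_k^{Db_k}\,u_b\,,
\qquad u_b\in F_D\,.$$
Hence $h_{2D}\leq 2^{k+1}h_D$. So one of the $D$ ratios $h_j/h_{j+1}$ is at
least $2^{-(k+1)/D}\geq 1-(k+1)/D$.\qed

\subsection{Counting points near a subspace}
\begin{lemma}\label{count}
Let $F\subset\bR$ be a non-empty finite set whose points are at least $\eta$
apart, and let $U\subseteq\bR^n$ be an $m$-dimensional subspace. At most
$e^{3n}|F|^m$ points of $F^n$ lie within Euclidean distance $\eta\sqrt n/2$ of $U$.
\end{lemma}
\proof
Write such a point as $y=u+w$, where $u\in U$ and $\|w\|_2\leq\eta\sqrt n/2$.
Rounding the coordinates of $2w/\eta$ towards zero gives $z\in\bZ^n$ with
$\|z\|_1\leq n$ and $\|w-\eta z/2\|_\infty<\eta/2$. Thus the affine subspace
$U+\eta z/2$ meets the open cube of side $\eta$ centered at $y$. The number of
possible vectors $z$ is at most $\sum_{z\in\bZ^n}2^{n-\|z\|_1}=6^n$.

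Cut $\bR^n$ by the hyperplanes on which some coordinate equals the midpoint of
two consecutive elements of $F$. There are fewer than $n|F|$ of them, and the
cubes around distinct points of $F^n$ lie in distinct open cells. By the usual
bound on the number of regions of a hyperplane arrangement, an $m$-dimensional
affine subspace meets at most
$$\sum_{i\leq m}\binom{n|F|}{i}\leq|F|^m\sum_{i\leq m}\frac{n^i}{i!}
\leq e^n|F|^m$$
open cells. Since $6e<e^3$, the lemma follows.\qed

\subsection{The gap estimate}
\begin{theorem}\label{small}
Let $A$ be a $(k,L)$-pencil of size $n$, let $t\in\bR^k$ and $D\geq 1$. Then
$A(t)$ has at most $(k+6)n/D$ singular values in the interval
$(0,\delta(t,L,D)]$.
\end{theorem}
\proof
Write $\delta=\delta(t,L,D)$ and let $\eta$ be the numerator in its definition.
Since $F_{2D}$ is symmetric, its elements have absolute value at most
$\eta/(2\delta)$. Let $\rho$ be the rank of $A(t)$, let $m$ be the number of its
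singular values exceeding $\delta$, and let $U$ be the span of the corresponding
left singular vectors. Take $j$ from Lemma \ref{folner}.

We estimate the size of $A(t)F_j^{\,n}$ in two ways. The vectors supported on
$\rho$ independent columns have distinct images, so the size is at least
$|F_j|^\rho$. On the other hand, for $v\in F_j^{\,n}$ the distance of $A(t)v$
from $U$ is at most $\delta\|v\|_2\leq\eta\sqrt n/2$. By (\ref{invariant}) and
Lemma \ref{count} the size is at most $e^{3n}|F_{j+1}|^m$. Therefore
$\rho h_j\leq 3n+mh_{j+1}$, and
$$\rho-m\leq\rho\Big(1-\frac{h_j}{h_{j+1}}\Big)+\frac{3n}{h_{j+1}}
\leq\frac{(k+1)n}{D}+\frac{3n}{D\ln 2}\leq\frac{(k+6)n}{D}\,.\qed$$

\vskip0.1in\noindent
{\bf Remark:} For $k=0$ we have $\delta=1/(2L^{2D})$, and the theorem is the
logarithmic estimate of L\"uck. For algebraic $t$, Liouville's inequality gives
$\delta\geq e^{-cD}$ with $c=c(t,L)$. In what follows we only use $\delta>0$.

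\subsection{Weak convergence implies uniform convergence}
\begin{proposition}\label{kolmogorov}
Let $A,B$ be symmetric $(k,L)$-pencils, possibly of different sizes. For all
$t\in\bR^k$ and $D\geq 1$,
$$\|N_{A(t)}-N_{B(t)}\|_\infty\leq\sqrt{\frac{2(k+6)}{D}}
+\frac{2\,\|N_{A(t)}-N_{B(t)}\|_{L^1(\bR)}}{\delta(t,2L,D)}\,.$$
\end{proposition}
\proof
Put $\theta=(k+6)/D$ and $\delta=\delta(t,2L,D)$. Let $\kappa$ be the average of
the normalized eigenvalue counting measures of $A(t)$ and $B(t)$. It is the
corresponding measure of $C(t)$, where $C$ is a suitable direct sum of copies of
$A$ and $B$. Theorem \ref{small}, applied to the $(k,2L)$-pencil
$C\otimes 1-1\otimes C$, gives
$$(\kappa\times\kappa)\{(x,y)\,:\,0<|x-y|\leq\delta\}\leq\theta\,.$$
Fix $\lambda$ and consider $I_-=(\lambda-\delta/2,\lambda]$ and
$I_+=(\lambda,\lambda+\delta/2]$. Then $2\kappa(I_-)\kappa(I_+)\leq\theta$, so one
of these intervals, say $I$, has $\kappa(I)\leq\sqrt{\theta/2}$. On $I$ the
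function $N_{A(t)}-N_{B(t)}$ differs from its value at $\lambda$ by at most
$2\kappa(I)\leq\sqrt{2\theta}$. Averaging over $I$ proves the claim.\qed

\begin{corollary}\label{weakuniform}
Let $A^{(1)},A^{(2)},\dots$ be symmetric $(k,L)$-pencils and $t\in\bR^k$. If the
functions $N_{A^{(n)}(t)}$ converge to a right continuous monotone function
$\sigma$ at its continuity points, then they converge to $\sigma$ uniformly.
\end{corollary}
\proof
The spectra lie in a common bounded interval, so
$\|N_{A^{(n)}(t)}-\sigma\|_{L^1}\to 0$. By Proposition \ref{kolmogorov} the
sequence is Cauchy in the supremum norm. Its uniform limit is right continuous
and agrees with $\sigma$ on a dense set, hence everywhere.\qed

\section{The inertia of matrix pencils}\label{inertia}
For a Hermitian matrix or form $B$ let $\nu_+(B)$ and $\nu_-(B)$ be the numbers
of its positive and negative eigenvalues. This section is devoted to the following
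theorem.

\begin{theorem}\label{partition}
For all $k$, $L$ and $\e>0$ there is a partition of $\bR^k$ into finitely many
semialgebraic sets with the following property. If $t$ and $\tau$ are in the same
part, then for every $n$ and every symmetric $(k,L)$-pencil $A$ of size $n$,
$$|\nu_\pm(A(t))-\nu_\pm(A(\tau))|\leq\e n\,.$$
\end{theorem}
Theorem \ref{small} controls the eigenvalues near a fixed $t$. Now $t$ may go to
infinity or approach a special value, and the eigenvalues then spread over an
unbounded number of scales. We shall split off almost all of the quadratic form
in boundedly many blocks, each of which has a single scale.

Throughout the section $k$ and $L$ are fixed. A {\bf family} is an object that
depends on a symmetric $(k,L)$-pencil $A$, and $n$ is always the size of $A$.

\subsection{Definable families}
A family of linear maps $\bR^{bn}\to\bR^{an}$ is {\bf basic} if it has the form
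$$C\otimes 1+\sum_{j=0}^kC_j\otimes A_j\,,$$
where $C,C_0,\dots,C_k$ are real $a\times b$ matrices not depending on $A$.
Transposes and block matrices of basic families are basic, and each basic family
is bounded in norm.

A family of subspaces $W\subseteq\bR^{an}$ is {\bf definable} if
$W=\{x\,:\,Bx\in\im B'\}$ for some basic families $B,B'$. Equivalently, $W$ is
given by a finite system of homogeneous linear equations with basic coefficients, in which
some of the vector unknowns are existentially quantified. A family of linear maps
is definable if the family of its graphs is. We write $R^+$ for the
Moore--Penrose inverse of $R$, and $\perp$ always refers to the Euclidean
structure.

\begin{lemma}\label{closure}
Definable subspaces are closed under intersections, orthogonal complements, and
images and preimages under definable maps. Basic maps, orthogonal projections
onto definable subspaces, and products and Moore--Penrose inverses of definable
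maps are definable.
\end{lemma}
\proof
The orthogonal complement of $\{x:Bx\in\im B'\}$ is
$\{B^{\top}u\,:\,B'^{\top}u=0\}$, so it is definable. The claims about
intersections, images, preimages, basic maps and products follow by combining
systems of equations. The projection $P_W$ is given by $y\in W$, $x-y\in W^\perp$.
Finally, $x=R^+y$ if and only if $x\in(\ker R)^\perp$ and
$y-Rx\in(\im R)^\perp$.\qed

\begin{lemma}\label{tame}
Let $R$ be a definable family of maps and $\e>0$. There is a $\gamma>0$ such that
for every $A$, the map $R$ has at most $\e n$ singular values in $(0,\gamma]$.
\end{lemma}
\proof
Call a family almost bounded if for each $\e>0$ there is an $M$ such that every
member has at most $\e n$ singular values exceeding $M$. We have to show that
$R^+$ is almost bounded.

Let $B$ be basic. Pad it with zeros to a square matrix, and regard the entries of
$C,C_0,\dots,C_k$ as parameters. Then $B$ is the value at $t'$ of a
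$(k',L')$-pencil of size $\max(a,b)n$, where $k'$, $L'$ and $t'$ do not depend on
$A$. By Theorem \ref{small}, $B^+$ is almost bounded.

By Lemma \ref{closure}, the relation $y=R^+x$ holds if and only if there is a $z$
with $B(y,z)=B'x$, for certain basic families $B,B'$. This equation is solvable for
each $x$, so $B^+B'x$ is one of its solutions. Hence $R^+$ is the product of a
coordinate projection, $B^+$ and $B'$, and it is almost bounded.\qed

\subsection{Orders of magnitude along an ultrafilter}
Fix an ultrafilter $\cU$ on the set $\bR^k$. The polynomials that vanish on some
member of $\cU$ form a prime ideal of $\bR[T_1,\dots,T_k]$. The ideal is finitely
generated, so its zero set $Z$ belongs to $\cU$. Let $\cO$ be the quotient ring,
whose elements we view as functions on $Z$, and let $K$ be its field of
fractions. Denote by $E_D\subseteq\cO$ the image of the polynomials of degree at
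most $D$ in each variable. Dimensions are taken over $\bR$ unless $K$ is
indicated.

\begin{lemma}\label{growth}
\begin{enumerate}
\item $\dim E_{2D+1}\leq 2^k\dim E_D$.
\item For all $a\geq 0$ and $\e>0$ there is a $D\geq a$ with
$\dim E_{D+a+1}\leq(1+\e)\dim E_D$.
\item Each non-zero finite dimensional subspace $E\subseteq\cO$ has a basis
$e_1,\dots,e_J$ such that $\{e_j>0\}\in\cU$ for all $j$, and
$\lim_\cU e_l/e_j=0$ for $l>j$.
\end{enumerate}
\end{lemma}
\proof
The space $E_{2D+1}$ is the sum of the $2^k$ spaces
$T_1^{(D+1)b_1}\cdots T_k^{(D+1)b_k}E_D$, $b\in\{0,1\}^k$. If the second claim
failed, $\dim E_D$ would grow exponentially, whereas
$1\leq\dim E_D\leq(D+1)^k$. For the third, take any basis of $E$. One of its
elements has the largest absolute value on a member of $\cU$. Call it $e_1$,
changing its sign so that $\{e_1>0\}\in\cU$. Then $f\mapsto\lim_\cU f/e_1$ is a
linear functional on $E$ taking the value $1$ at $e_1$. Apply induction to its
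kernel.\qed

\vskip0.1in
Consider the symmetric bilinear form $\beta(x,y)=x^{\top}A(T)y$ on $K^n$, and let
$\rho$ be its rank over $K$. For each $D$ we fix a basis of $E_D$ and use it to
identify $E_D^{\,n}$ with $\bR^{(\dim E_D)n}$. We also fix a basis
$e_1,\dots,e_J$ of $E_{2D+1}$ as in Lemma \ref{growth}. On $E_D^{\,n}$ we can then write
\begin{equation}\label{expansion}
\beta=e_1Q_1+e_2Q_2+\dots+e_JQ_J\,,
\end{equation}
where the $Q_j$ are real symmetric forms. Their matrices are basic families,
because the multiplication table of $\cO$ does not depend on $A$. We suppress the
dependence of $J$, $e_j$ and $Q_j$ on $D$.

\begin{definition}
A real subspace $Y\subseteq E_D^{\,n}$ is {\bf pure of level $j$} if
$Q_1,\dots,Q_{j-1}$ vanish on $Y\times Y$ and $Q_j$ is non-degenerate on $Y$.
The zero subspace is pure of every level.
\end{definition}
Let $Y$ be pure of level $j$. The Gram determinant of $\beta$ on a real basis of
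$Y$, divided by $e_j^{\dim Y}$, tends along $\cU$ to the Gram determinant of $Q_j$.
So it is a non-zero element of $\cO$. Consequently the $K$-span of $Y$ has
$K$-dimension $\dim Y$, and $\beta$ is non-degenerate on it.

\subsection{Splitting the quadratic form}
\begin{proposition}\label{split}
For every $\e>0$ there are integers $q$, $D_1,\dots,D_q$ and a finite list of
$q$-tuples $(Y_1,\dots,Y_q)$ of definable families $Y_i\subseteq E_{D_i}^{\,n}$
such that:
\begin{itemize}
\item In each tuple the spaces $Y_i$ are pairwise $\beta$-orthogonal, and $Y_i$ is
pure of a level $j_i$ that does not depend on $A$.
\item For every $A$, some tuple on the list satisfies
$\sum_i\dim Y_i\geq\rho-\e n$.
\end{itemize}
\end{proposition}
\proof
Let $q=\lceil 2^{k+2}/\e\rceil$ and $D_0=0$. By Lemma \ref{growth} choose
$D_i\geq D_{i-1}$ with
$$\dim E_{D_i+D_{i-1}+1}\leq(1+\e/4)\dim E_{D_i}\,.$$
The list will have one tuple for each sequence of levels $(j_1,\dots,j_q)$.

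Suppose that $Y_1,\dots,Y_{i-1}$ have been constructed, and write $D=D_i$. Let
$W_0$ be the space of vectors in $E_D^{\,n}$ that are $\beta$-orthogonal to
$Y_1,\dots,Y_{i-1}$. The real coordinates of $\beta$ on
$E_D^{\,n}\times E_{D_l}^{\,n}$ are given by basic families $B$, and $W_0$ is the
intersection of the finitely many spaces $(BY_l)^\perp$, $l<i$. Hence $W_0$ is
definable. Using (\ref{expansion}), define for $1\leq j\leq J$
$$W_j=W_{j-1}\cap(Q_jW_{j-1})^\perp\,,\qquad Y^{(j)}=W_{j-1}\cap W_j^\perp\,.$$
Thus $W_j$ is the radical of $Q_j$ on $W_{j-1}$, and $Y^{(j)}$ is a complement of
this radical. So $Y^{(j)}$ is definable and pure of level $j$. We set
$Y_i=Y^{(j_i)}$. This establishes the first property. For the second, fix $A$ and
let $m=\sum_{l<i}\dim Y_l$.

\vskip0.1in\noindent
{\bf Claim:} {\it If $\rho-m>\e n$, then $\dim Y^{(j)}>2^{-k-2}\e n$ for some $j$.}

\vskip0.1in\noindent
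The $K$-span of $Y_1,\dots,Y_{i-1}$ is non-degenerate of dimension $m$. Its
$\beta$-orthogonal complement $V$ has $K$-dimension $n-m$, and $\beta$ has rank
$\rho-m$ on $V$. The space $W_0=V\cap E_D^{\,n}$ is cut out of $E_D^{\,n}$ by $m$
real linear maps with values in $E_{D+D_{i-1}+1}$. As $m\leq n$,
\begin{equation}\label{lower}
\dim W_0\geq\Big(n-m-\frac{\e n}{4}\Big)\dim E_D\,.
\end{equation}
All the forms $Q_j$ vanish on $W_J\times W_J$. Therefore the $K$-span $V'$ of $W_J$ is a
totally isotropic subspace of $V$, and $\dim_KV'\leq n-m-(\rho-m)/2$. The
projection onto a suitable set of $\dim_KV'$ coordinates is injective on $V'$. It
embeds $W_J$ into $E_D^{\,\dim_KV'}$, so
\begin{equation}\label{upper}
\dim W_J\leq\Big(n-m-\frac{\rho-m}{2}\Big)\dim E_D\,.
\end{equation}
By (\ref{lower}) and (\ref{upper}),
$$\sum_{j=1}^J\dim Y^{(j)}=\dim W_0-\dim W_J>\frac{\e n}{4}\dim E_D\,.$$
Since $J=\dim E_{2D+1}\leq 2^k\dim E_D$, the claim follows.

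For the given $A$, choose $j_1,j_2,\dots$ successively so as to maximize
$\dim Y_i$. If $\sum_i\dim Y_i<\rho-\e n$, then the claim applies at all $q$ steps
and gives $\sum_i\dim Y_i>n$. This is a contradiction.\qed

\subsection{The proof of Theorem \ref{partition}}
Call a semialgebraic set $\Omega\subseteq\bR^k$ {\bf good} if, for every $A$, the
numbers $\nu_\pm(A(t))$ vary by at most $2\e n$ on $\Omega$. We first show that
the ultrafilter $\cU$ contains a good set.

Take the list from Proposition \ref{split}. Apply Lemma \ref{tame} to the finitely
many definable families $P_{Y_i}Q_{j_i}P_{Y_i}$. Since $Q_{j_i}$ is
non-degenerate on $Y_i$, we obtain a $\gamma>0$ such that the restriction of
$Q_{j_i}$ to $Y_i$ always has at most $\e n/q$ eigenvalues in $[-\gamma,\gamma]$.
Let $M$ bound the norms of all the $Q_j$ occurring in (\ref{expansion}) for
$D=D_1,\dots,D_q$. Let $\Omega$ be the set of those $t\in Z$ for which
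$$e_j(t)>0\quad\mbox{and}\quad M\sum_{l>j}e_l(t)\leq\gamma\,e_j(t)$$
for all these $D$ and all $j$. This set is semialgebraic, belongs to $\cU$ and
does not depend on $A$.

Given $A$, choose a tuple with $\sum_i\dim Y_i\geq\rho-\e n$. Let $m_+$ be the
total number of eigenvalues of the forms $Q_{j_i}|_{Y_i}$ above $\gamma$, and let
$m_-$ be the total number below $-\gamma$. Then $m_++m_-\geq\rho-2\e n$. For
$t\in\Omega$ consider the real linear map
$$Y_1\oplus\dots\oplus Y_q\to\bR^n\,,\qquad
(y_1,\dots,y_q)\mapsto y_1(t)+\dots+y_q(t)\,.$$
The pullback of the form $A(t)$ under this map is an orthogonal direct sum. By
(\ref{expansion}), its $i$th summand is a positive multiple of $Q_{j_i}|_{Y_i}+R_i$,
where $\|R_i\|\leq\gamma$. A pullback cannot increase $\nu_\pm$, so
$\nu_\pm(A(t))\geq m_\pm$. The minors of $A(T)$ that are zero in $\cO$ vanish at
$t$, so $\rk A(t)\leq\rho$. Therefore
$$m_\pm\leq\nu_\pm(A(t))\leq\rho-m_\mp\leq m_\pm+2\e n\,,$$
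and $\Omega$ is good.

If no finite collection of good sets covered $\bR^k$, then the complements of the
good sets would be contained in an ultrafilter. We have just shown this to be
impossible. So there is a finite cover by good sets, and we refine it to a
partition. Replacing $\e$ by $\e/2$ finishes the proof.\qed

\section{Operators on graph sequences}\label{sequences}
\subsection{Weak convergence and local rules}
Here graphs are simple and locally finite, and their vertices and directed edges
are colored by elements of fixed countable sets. For a finite graph $G$ and an
isomorphism class $\alpha$ of rooted colored $r$-balls, let $p_G(\alpha)$ be the
proportion of vertices $x$ with $B_r(x)\in\alpha$. A sequence $\{G_n\}$ of finite
graphs is {\bf weakly convergent} if for each $r$ the distributions $p_{G_n}$
converge pointwise to a probability distribution. They then converge in total
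variation. For bounded degrees and finitely many colors this is the notion used in
the Introduction.

A {\bf rule of range $s$} is an arbitrary complex function $a$ on the isomorphism
classes of triples $(B_s(x),x,y)$, $y\in B_s(x)$. We write $\cR_s$ for the set of
these rules. On each graph $G$ a rule defines the Hermitian matrix
$$H_G^a(x,y)=a(B_s(x),x,y)+\overline{a(B_s(y),y,x)}\,,$$
with the convention that the entry is zero if $y\notin B_s(x)$. Every
self-adjoint pattern-invariant operator of range $s$ has this form: take $a$ to be
half of its kernel.

We shall use two standard facts. For Hermitian matrices of size $n$,
\begin{equation}\label{rank}
\|N_B-N_{B'}\|_\infty\leq\rk(B-B')/n\,.
\end{equation}
Also, a Hermitian matrix $B+iC$, with $B,C$ real, has the same spectral
distribution function as its {\bf real form}
$\left(\begin{smallmatrix}B&-C\\C&B\end{smallmatrix}\right)$, which is symmetric.

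\subsection{The uniform approximation theorem}
\begin{theorem}\label{sequence}
Let $\{G_n\}$ be a weakly convergent sequence of finite graphs and $s\geq 0$. For
each $a\in\cR_s$ there is a distribution function $\sigma_a$, depending only on
$a$ and on the limiting frequencies, such that
$$\limn\ \sup_{a\in\cR_s}\ \sup_{\lambda\in\bR}
\big|N_{H^a_{G_n}}(\lambda)-\sigma_a(\lambda)\big|=0\,.$$
\end{theorem}
\proof
Fix $\e>0$. Choose a finite set $\cL$ of classes of $s$-balls with
$p_{G_n}(\cL)\geq 1-\e$ for all $n$. Let $\Pi_n$ be the coordinate projection onto
the vertices of $G_n$ whose $s$-ball belongs to $\cL$. By (\ref{rank}), replacing
$H^a_{G_n}$ by $\Pi_nH^a_{G_n}\Pi_n$ changes the spectral distribution function by
at most $2\e$, whatever $a$ is.

The truncated matrix involves only the finitely many values of $a$ on triples
whose ball is in $\cL$. Let $t\in\bR^k$ list the real and imaginary parts of these
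values, together with $\lambda$. The real form of $\Pi_nH^a_{G_n}\Pi_n-\lambda$ is
then $A^{(n)}(t)$, where $A^{(n)}$ is a symmetric $(k,L)$-pencil that does not
depend on $a$ or $\lambda$. The numbers $k$ and $L$ depend only on $\cL$. We have
$$N_{\Pi_nH^a_{G_n}\Pi_n}(\lambda)=N_{A^{(n)}(t)}(0)
=1-\frac{\nu_+(A^{(n)}(t))}{2|V(G_n)|}=:\phi_n(t)\,.$$

Fix $t$. The diagonal entries of $A^{(n)}(t)^j$ at a vertex $x$ are bounded, and
they are determined by $B_{(j+1)s}(x)$. Hence the moments of the eigenvalue
distributions converge. The spectra are uniformly bounded, so these distributions
converge weakly. By Corollary \ref{weakuniform}, $\phi_n(t)$ converges.

Now choose one point in each part of the partition in Theorem \ref{partition}.
Each $\phi_n$ varies by at most $\e$ on each part, and the sequence converges at
the finitely many chosen points. Thus
$\limsup_{m,n\to\infty}\sup_t|\phi_m(t)-\phi_n(t)|\leq 2\e$, and
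$$\limsup_{m,n\to\infty}\ \sup_{a\in\cR_s}
\big\|N_{H^a_{G_m}}-N_{H^a_{G_n}}\big\|_\infty\leq 6\e\,.$$
Since $\e$ was arbitrary, the sequence is uniformly Cauchy. A uniform limit of
distribution functions is a distribution function. Two graph sequences with the
same limiting frequencies can be interlaced, so they have the same limits.\qed

\vskip0.1in
In the setting of \cite{E08}, the limit $\sigma_a$ is the spectral distribution
function of the limit operator in the von Neumann algebra of the sequence. Indeed,
that function is the weak limit by \cite[Theorem 1]{E08}.

\vskip0.1in\noindent
{\bf Remark:} Let $\Gamma$ be a sofic group, and let $P_n(g)$ be the permutation
matrices of a sofic approximation. Fix a finite set $\Sigma\subset\Gamma$ and an
integer $b$. For $B=\sum_{g\in\Sigma}B_g\,g$ with $B_g\in M_b(\bC)$, put
$B_n=\sum_gB_g\otimes P_n(g)$. The real form of
$\left(\begin{smallmatrix}0&B_n\\B_n^*&0\end{smallmatrix}\right)$ is the value of
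a symmetric pencil at the point listing the real and imaginary parts of the entries of the $B_g$. Its moments
converge to those of the corresponding matrix over $\bC\Gamma$. By Corollary
\ref{weakuniform} the atoms at zero converge as well, which is Statement
\ref{s3}. By Theorem \ref{partition}, the convergence of the ranks is uniform over
all such $B$.

\subsection{Random potentials}
In the setting of \cite{DPS}, a sofic approximation is colored by a model of a
finite-state process. Local and empirical convergence means that the colored
graphs are weakly convergent in probability. So Theorem \ref{sequence} extends
\cite[Theorem C]{DPS} from rational to all real potentials, uniformly in the
potential.

Uniformity in the operator also lets us treat independent potentials with an
arbitrary law. Glivenko--Cantelli theorems of this kind were obtained for lattices
in \cite{SSV}. Let $\omega(x)$, $x\in V(G_n)$, be independent and uniform on
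$(0,1)$. Every law on $\bR$ is the law of $f(\omega(x))$ for some non-decreasing
$f:(0,1)\to\bR$. We write $f(\omega)$ for the corresponding diagonal matrix.

\begin{corollary}
Let $\{G_n\}$ be weakly convergent, with bounded degrees and $|V(G_n)|\geq n$.
There are non-random distribution functions $\sigma_{a,f}$ such that almost surely
$$\limn\ \sup_{a\in\cR_s}\ \sup_{f}
\big\|N_{H^a_{G_n}+f(\omega)}-\sigma_{a,f}\big\|_\infty=0\,,$$
where $f$ runs over all non-decreasing functions.
\end{corollary}
\proof
For $M\geq 2$ give $x$ the extra color $c(x)=\lceil M\omega(x)\rceil$, taken
modulo $M$. By Azuma's inequality and the Borel--Cantelli lemma, almost surely the
recolored sequences are weakly convergent for all $M$. The limiting frequencies
are non-random, and they are the same for the colorings $c$ and $c-1$.

Put $g(0)=0$ and $g(i)=f(i/M)$ for $1\leq i<M$. By Theorem \ref{sequence}, the
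spectral distribution functions of $H^a_{G_n}+g(c)$ and of $H^a_{G_n}+g(c-1)$
converge to the same limit $\sigma^M_{a,f}$, uniformly in $a$ and $f$. Outside the
vertices of color $0$ or $1$ we have $g(c-1)\leq f(\omega)\leq g(c)$. By
(\ref{rank}) and the monotonicity of eigenvalues,
$$\limsup_{n\to\infty}\ \sup_{a,f}
\big\|N_{H^a_{G_n}+f(\omega)}-\sigma^M_{a,f}\big\|_\infty\leq 2/M\,.$$
Thus $\sigma^M_{a,f}$ is uniformly Cauchy in $M$, and its limit has the required
property.\qed

\section{Operators on infinite graphs}\label{infinite}
In this section degrees are bounded and each graph has finitely many colors.

\subsection{An amenable graph built from expanders}
The antiexpander condition of Statement \ref{s1} does not follow from uniform patch
frequency. Let $\Lambda_1,\Lambda_2,\dots$ be connected $d$-regular expanders with
girth tending to infinity. Choose $u_m,v_m\in V(\Lambda_m)$ whose distance tends
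to infinity, and form $G$ by joining $v_m$ to $u_{m+1}$ for every $m$. Then
$\{\Lambda_m\}$ is a \Fo\ sequence which is not an antiexpander.

Let $\{G_n\}$ be any \Fo\ sequence in $G$, and suppose that $G_n$ meets $j_n$ of the
graphs $\Lambda_m$. Being connected, it contains a path from $u_m$ to $v_m$ in all
but two of them. Hence $j_n=o(|V(G_n)|)$. For fixed $r$ and large $m$, only
boundedly many vertices of $\Lambda_m$ have an $r$-ball in $G$ different from that
of the $d$-regular tree. So $\{G_n\}$ converges weakly to this tree, and $G$ has
uniform patch frequency.

\subsection{The main result}
\begin{theorem}\label{main}
For an amenable graph $G$ the following are equivalent.
\begin{enumerate}
\item $G$ has uniform patch frequency.
\item The integrated density of states exists for every self-adjoint
pattern-invariant operator of finite range.
\item There are distribution functions $\sigma_H$ such that, for every $s$ and
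every \Fo\ sequence,
$$\limn\ \sup_H\|N_{H_n}-\sigma_H\|_\infty=0\,,$$
where $H$ runs over all self-adjoint pattern-invariant operators of range $s$.
\end{enumerate}
Moreover, on any amenable graph, if the integrated density of states of one such
operator exists, then it exists uniformly.
\end{theorem}
\proof
Let $\{G_n\}$ be a \Fo\ sequence. For each $r$, the number of vertices $x$ of $G_n$
whose $r$-ball in $G$ is not contained in $G_n$ is $O(|\partial G_n|)$.

Assume the first condition and write $H=H_G^a$ with $a\in\cR_s$. The entries
$H_n(x,y)$ and $H^a_{G_n}(x,y)$ agree if the $s$-balls of $x$ and $y$ in $G$ are
contained in $G_n$. Hence $\rk(H_n-H^a_{G_n})=o(|V(G_n)|)$, uniformly in $a$.
Interlacing two \Fo\ sequences gives a \Fo\ sequence, so all of them have the same
limiting frequencies. The third condition now follows from Theorem \ref{sequence}
and (\ref{rank}). It clearly implies the second.

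Assume the second condition and let $\alpha$ be a class of $r$-balls. Let $H$ be
the diagonal projection onto the vertices whose $r$-ball in $G$ belongs to $\alpha$.
For all $0\leq\lambda<1$ we have $N_{H_n}(\lambda)=1-p_{G_n}(\alpha)+o(1)$. The
integrated density of states has a continuity point in this interval, so
$p_{G_n}(\alpha)$ converges. This is the first condition.

Finally, a fixed operator $H$ has finitely many distinct entries. The real forms
of its compressions are therefore values of symmetric $(k,L)$-pencils at one
point $t$, with $k$, $L$ and $t$ independent of $n$. The last assertion follows
from Corollary \ref{weakuniform}.\qed

\vskip0.1in\noindent
{\bf Remark:} The Laplacian of $G_n$ and the compression of the Laplacian of $G$
differ in rank by at most $|\partial G_n|$. By (\ref{rank}), either may be used in
the theorem.

\subsection{Dependence on the number of colors}
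By compactness, Theorem \ref{sequence} has a finite form. Fix a degree bound $d$,
finite sets of colors, a range $s$ and $\e>0$. Then there are $r$ and $\eta>0$ such
that, for finite graphs $G,G'$ and with $\alpha$ running over the $r$-balls,
\begin{equation}\label{finite}
\sum_\alpha|p_G(\alpha)-p_{G'}(\alpha)|\leq\eta\quad\Longrightarrow\quad
\sup_{a\in\cR_s}\|N_{H^a_G}-N_{H^a_{G'}}\|_\infty\leq\e\,.
\end{equation}
Otherwise a subsequence of the pairs of counterexamples could be interlaced to a
weakly convergent sequence violating the theorem.

\begin{question}\label{colors}
Can $r$ and $\eta$ be chosen independently of the sets of colors?
\end{question}
We could not decide this. To explain the difficulty, recall that a {\bf linear
circuit} is a sequence of gates $z=bu+cv$, where $b,c$ are arbitrary complex
constants and $u,v$ are inputs or earlier gates. Proving superlinear lower bounds for explicit
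matrices in this model is a long-standing problem, see \cite{Val}. Let $g(m)$ be the
least number of gates needed for the discrete Fourier transform of order $m$. It is
now known that $g(m)=o(m\log m)$ \cite{OAI}, and to our knowledge no superlinear
lower bound has been proved.

\begin{proposition}
If Question \ref{colors} has a positive answer for $d=3$ and $s=1$, then
$g(m)/m\to\infty$.
\end{proposition}
\proof
Suppose that $g(m)=O(m)$ for infinitely many $m$. After inserting copying gates, we
have circuits with $g=O(m)$ gates in which the outputs are distinct gates and each
variable is used at most twice. Set all but the first $l=\lfloor m/4\rfloor$ inputs
to zero. The gate equations form a $g\times(g+l)$ matrix $M$ of rank $g$, with at
most three non-zero entries in each row and column. Its kernel is parametrized by
the polynomials $f$ of degree less than $l$, and the outputs are $f(\zeta^j)$,
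where $\zeta=e^{2\pi i/m}$.

For $\theta\in\bR^m$ let $\Theta$ be the diagonal matrix with $\theta_j$ at the
$j$th output and zero elsewhere. Put
$H_\theta=\left(\begin{smallmatrix}\Theta&M^*\\M&0\end{smallmatrix}\right)$. Since
$M$ is onto,
$$\nu_+(H_\theta)=g+\nu_+(\Theta|_{\ker M})\,,\qquad
\Theta|_{\ker M}:\ f\mapsto\sum_j\theta_j|f(\zeta^j)|^2\,.$$
Let $\Xi\subset\bR^m$ be the orthogonal complement of the samples of the real
trigonometric polynomials of degree less than $l$. For $\xi\in\Xi$ we get
$\nu_+(H_\xi)=g$ and $\nu_+(H_{\xi+{\bf 1}})=g+l$, where ${\bf 1}=(1,\dots,1)$.

A non-zero trigonometric polynomial of degree less than $l$ has fewer than $m/2$
zeros. So for each set $J$ of at most $m/2$ coordinates, the restriction
$\Xi\to\bR^J$ is onto. Choose $\xi_J\in\Xi$ equal to $1$ on $J$. Since abelian
groups are amenable, for any $\eta>0$ there is a finite non-empty $\Phi\subset\Xi$
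with $|(\Phi+\xi_J)\triangle\Phi|\leq\eta|\Phi|$ for all these $J$.

Let $G_\theta$ be the graph of $H_\theta$, with vertices and directed edges colored
by the matrix entries. Its degrees are at most $3$, and the rule of range $1$ that
reads off the colors produces $H_\theta$. Let $G$ and $G'$ be the disjoint unions of
the graphs $G_\xi$ and $G_{\xi+{\bf 1}}$, respectively, over $\xi\in\Phi$. Given $r$,
take $m$ so large that every $r$-ball contains at most $m/2$ outputs. If $J$ is the
set of outputs in $B_r(x)$, then this ball is colored identically in
$G_{\xi+{\bf 1}}$ and in $G_{\xi+\xi_J}$. Thus $G$ and $G'$ satisfy the hypothesis of
(\ref{finite}). But the two spectral distribution functions differ at $0$ by
$l/(2g+l)$, which is bounded below independently of $r$ and $\eta$.\qed

\vskip0.1in
The proof uses the fact that Reed--Solomon codes have constant rate while the
coordinatewise products of codewords span a code of large distance. Codes with
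these properties and with sparse parity checks were recently constructed over
finite fields \cite{GJ}. We know of no such construction in characteristic zero.

\begin{thebibliography}{99}
\bibitem{ATV} M. Ab\'ert, A. Thom and B. Vir\'ag, {\it Benjamini--Schramm
convergence and pointwise convergence of the spectral measure}, preprint (2013).

\bibitem{BS} I. Benjamini and O. Schramm, {\it Recurrence of distributional limits
of finite planar graphs}, Electron. J. Probab. {\bf 6} (2001), no. 23.

\bibitem{DLM} J. Dodziuk, P. Linnell, V. Mathai, T. Schick and S. Yates,
{\it Approximating $L^2$-invariants and the Atiyah conjecture}, Comm. Pure Appl.
Math. {\bf 56} (2003), 839--873.

\bibitem{DPS} M. Donoso-Echenique, F. Pogorzelski and M. Schr\"odl-Baumann,
{\it Random operators, spectral measures, and local empirical convergence in sofic
groups}, arXiv:2603.01610.

\bibitem{E03} G. Elek, {\it The amenability of affine algebras}, J. Algebra
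{\bf 264} (2003), 469--478.

\bibitem{E08} G. Elek, {\it $L^2$-spectral invariants and convergent sequences of
finite graphs}, J. Funct. Anal. {\bf 254} (2008), 2667--2689; arXiv:0709.1261.

\bibitem{E12} G. Elek, {\it Finite graphs and amenability}, J. Funct. Anal.
{\bf 263} (2012), 2593--2614.

\bibitem{GJ} W. Gay and F. G. Jeronimo, {\it Constant-query PCPs of length
$O(n\log n)$ for Circuit-SAT via code-to-PCP holography}, arXiv:2611.37771.

\bibitem{Jai} A. Jaikin-Zapirain, {\it The base change in the Atiyah and the L\"uck
approximation conjectures}, Geom. Funct. Anal. {\bf 29} (2019), 464--538.

\bibitem{LS} D. Lenz and P. Stollmann, {\it An ergodic theorem for Delone dynamical
systems and existence of the integrated density of states}, J. Anal. Math.
{\bf 97} (2005), 1--24.

\bibitem{Lueck} W. L\"uck, {\it Approximating $L^2$-invariants by their
finite-dimensional analogues}, Geom. Funct. Anal. {\bf 4} (1994), 455--481.

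\bibitem{MOMK} A. S. Motahari, S. Oveis-Gharan, M. A. Maddah-Ali and A. K. Khandani,
{\it Real interference alignment: exploiting the potential of single antenna
systems}, IEEE Trans. Inform. Theory {\bf 60} (2014), 4799--4810.

\bibitem{NS} I. Newman and C. Sohler, {\it Every property of hyperfinite graphs is
testable}, SIAM J. Comput. {\bf 42} (2013), 1095--1112.

\bibitem{OAI} OpenAI, {\it An explicit power saving for the exact discrete Fourier
transform}, preprint (2026), github.com/openai/math.

\bibitem{Pog} F. Pogorzelski, {\it Convergence theorems for graph sequences},
arXiv:1304.0945.

\bibitem{SSV} C. Schumacher, F. Schwarzenberger and I. Veseli\'c, {\it A
Glivenko--Cantelli theorem for almost additive functions on lattices}, Stochastic
Process. Appl. {\bf 127} (2017), 179--208.

\bibitem{Thom} A. Thom, {\it Sofic groups and Diophantine approximation}, Comm. Pure
Appl. Math. {\bf 61} (2008), 1155--1171.

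\bibitem{Val} L. G. Valiant, {\it Graph-theoretic arguments in low-level
complexity}, Mathematical Foundations of Computer Science 1977, Lecture Notes in
Comput. Sci. {\bf 53}, 162--176.
\end{thebibliography}

\end{document}
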